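\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Sharp Strichartz estimates and counterexamples for the wave equation in a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $d\geq 2$ and let $\Omega=\{(x,y): x>0,\ y\in\R^{d-1}\}$, with Lebesgue measure. Set $\Delta_D=\partial_x^2+(1+x)\Delta_y$ and denote by $P$ the Dirichlet realization of $-\Delta_D$. This is Friedlander's model of a strictly convex domain. In \cite{iv10}, Ivanovici proved for $d=2$ that waves in $\Omega$ lose at least $\frac16(\frac14-\frac1r)$ derivatives in the sharp $L^q_tL^r$ estimates of the free space, and she asked for the exact range of exponents in every dimension. We answer this question for $\Omega$, endpoints included, and we compute the loss outside this range.

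\begin{dfn}
For $2\leq q,r\leq\infty$ put
\[
\sigma=\frac12-\frac1r,\qquad \beta=d\sigma-\frac1q .
\]
The pair $(q,r)$ is \emph{admissible} if $\frac1q\leq\frac{d-1}{2}\sigma$, and \emph{sharp} if equality holds. A sharp pair is \emph{exceptional} if $d=3$ and $2<r\leq4$, or if $d\in\{4,5\}$ and $r=4$. For $0<h\leq1$, let $C(h)$ be the best constant in
\[
\|e^{it\sqrt P}f\|_{L^q([0,1],L^r(\Omega))}\leq C(h)\|f\|_{L^2(\Omega)},\qquad f=1_{[1/2,2]}(h\sqrt P)f .
\]
The Strichartz estimate \emph{holds with loss} $\delta\geq0$ if $C(h)=O(h^{-\beta-\delta})$.
\end{dfn}

A solution of $(\partial_t^2-\Delta_D)V=0$ at frequency $1/h$ is a sum of two half-waves, so this is the usual notion, and $\delta=0$ is the estimate of the free space. Our main result is the following.

\begin{thm}\label{main}
Let $(q,r)$ be admissible, and set
\[
\delta_2(q,r)=\Big(\frac{5}{6q}-\frac{\sigma}{3}\Big)_+,\qquad
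\delta_d(q,r)=\Big(\frac1q-\frac{d-1}{2}\sigma+\frac29\Big(\frac14-\frac1r\Big)\Big)_+\quad(d\geq3).
\]
If $(q,r)$ is not exceptional, the Strichartz estimate holds with loss $\delta$ if and only if $\delta\geq\delta_d(q,r)$. If $(q,r)$ is exceptional, it holds with loss $\delta$ if and only if $\delta>0$, and $C(h)\gtrsim h^{-\beta}|\log h|^{1/\max(q,r)}$ for small $h$.
\end{thm}

\begin{rmq}
Here is what this says in each dimension.
\begin{itemize}
\item For $d=2$ there is no loss exactly when $\frac5q+\frac2r\leq1$. On the sharp line the loss is $\frac1{12}(\frac12-\frac1r)$. The bound of \cite{iv10} is thus optimal at $r=\infty$, and only there.
\item For $d=3,4$ the loss on the sharp line is $\frac29(\frac14-\frac1r)$ when $r>4$. For $d=3$, the lossless $L^q_tL^\infty$ estimate holds if and only if $q\geq\frac94$, and no sharp pair except $(\infty,2)$ is lossless. In particular Strichartz's original $L^4_{t,x}$ estimate fails.
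\item For $d=5$ only the endpoint $(2,4)$ fails. For $d\geq6$ all the estimates of the free space hold.
\end{itemize}
\end{rmq}

Let us recall what was known. Positive results give lossless estimates in a range $\frac1q\leq(\frac{d-1}2-c)\sigma$. For $d=2$, Blair, Smith and Sogge \cite{bss} obtained $c=\frac16$ in any smooth domain. For $\Omega$, Ivanovici, Lebeau and Planchon proved the optimal dispersive estimate \cite{ilp14}, which gives $c=\frac14$. They later reached $c=\frac19$ for $d=2$ and announced $c\leq\frac16$ for $d\geq3$ \cite{ilp21a}. In general strictly convex domains of dimension $d\geq3$, any $c>\frac14-\frac1{4d}$ is allowed \cite{illp}; see \cite{is} for the Neumann problem. None of these results covers a sharp pair other than $(\infty,2)$.

On the negative side, the loss $\frac16(\frac14-\frac1r)$ was extended to higher dimensions and to general domains in \cite{iv12}. To our knowledge it had not been improved for $d\geq3$; see \cite{ilp21b}. For $d=2$, the counterexample of \cite{ilp21b} shows that $c\geq\frac1{10}$, which left a gap between $\frac1{10}$ and $\frac19$. The two-dimensional lower bound in Theorem \ref{main} is a quantitative form of that counterexample, and we do not claim it as new. What is new is the matching upper bounds in all dimensions, the constant $\frac29$, and the logarithmic failures.

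The counterexample for $d\geq3$ rests on one observation. The frequency of a gallery mode is concave in the index of the mode and convex in the transverse tangential frequencies, so that the two dispersions cancel along a line. Null lines play the same role for the nonelliptic Schr\"odinger equation \cite{rvv}. For the upper bounds we use the localization in the height of the caustic and the Airy--Poisson formula of \cite{ilp21a,illp}. We then split each mode according to the distance to its own caustic, in the spirit of the angular decomposition of Smith and Sogge \cite{ss}. Pointwise bounds on the resulting kernels are not sufficient, and we interpolate them with $L^2$ and Hilbert--Schmidt bounds over one period of the billiard flow.

\begin{rmq}
We make no claim about other convex domains. The cancellation above uses the translation invariance of $\Omega$, and we do not know whether $\frac29$ is universal. We also do not determine the exact power of the logarithm for exceptional pairs.
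\end{rmq}

In Section \ref{modes} we study gallery modes and the associated kernels. Section \ref{counter} contains the counterexamples. Section \ref{long} gives estimates over many reflections, which are summed in Section \ref{end}. The classical results that we use are stated in the Appendix. We write $\jb z=(1+z^2)^{1/2}$. Implicit constants depend only on $d$ and on the exponents.

\section{Whispering gallery modes}\label{modes}

\subsection{Spectral decomposition}

Let $\eta$ be dual to $y$, let $\rho=|\eta|$, and let $-\omega_k$, $k\geq1$, be the zeros of $Ai$. The Dirichlet operator $-\partial_x^2+(1+x)\rho^2$ has orthonormal eigenfunctions $e_k$ and eigenvalues $\tau_k^2$, where
\[
e_k(x,\rho)=\frac{\rho^{1/3}Ai(\rho^{2/3}(x-a_k))}{Ai'(-\omega_k)},\qquad a_k=\omega_k\rho^{-2/3},\qquad \tau_k=\rho\sqrt{1+a_k}.
\]
The number $a_k$ is the height of the caustic. Every $f\in L^2(\Omega)$ has an expansion in modes $(k,\eta)$, with $\|f\|_2^2=(2\pi)^{d-1}\sum\|f_k\|_2^2$ and
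\begin{equation}\label{expand}
u=e^{it\sqrt P}f=\sum_k\int e^{i(t\tau_k+y\cdot\eta)}e_k(x,\rho)f_k(\eta)\,d\eta .
\end{equation}
Put $\kappa_k=\frac23\omega_k^{3/2}=\pi(k-\frac14)+O(1/k)$ and define $G$ by $G(\frac23a^{3/2})=\sqrt{1+a}$. Then $\tau_k=\rho\,G(\kappa_k/\rho)$, and at the point $\frac23a^{3/2}$,
\begin{equation}\label{G}
G'=\frac1{2\sqrt{a(1+a)}},\qquad G''=-\frac{1+2a}{4a^2(1+a)^{3/2}},\qquad G'''=O(a^{-7/2})\ \ (a\leq1).
\end{equation}
In particular $\tau_{k+1}-\tau_k\sim(a_k(1+a_k))^{-1/2}$.

Fix a small $\gamma_0>0$ and let $\gamma$ run over the numbers $2^{-j}\gamma_0$, $j\geq0$. Let $\cH_\gamma$ be the space of data whose modes satisfy $\frac18\leq h\tau_k\leq8$, together with $\gamma/4\leq a_k\leq4\gamma$ if $\gamma<\gamma_0$, and $a_k\geq\gamma_0$ if $\gamma=\gamma_0$. This space is trivial unless
\[
\lambda:=\gamma^{3/2}/h\gtrsim1 .
\]
Any $f=1_{[1/2,2]}(h\sqrt P)f$ is an orthogonal sum $\sum_\gamma f^\gamma$ with $f^\gamma\in\cH_\gamma$. Here, for $\gamma<\gamma_0$, $f^\gamma$ retains the modes with $\gamma\leq a_k<2\gamma$.

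The operator $P_\gamma=-\gamma^{-1}\partial_x^2-(1+x/\gamma)\Delta_y$ multiplies each mode by $\rho^2(1+a_k/\gamma)$, which is $O(h^{-2})$ on $\cH_\gamma$. Write $u=e^{-h^2P_\gamma}(e^{h^2P_\gamma}u)$ and use \eqref{heat}. We see that a bound in $L^qL^{r_0}$ for all data in $\cH_\gamma$ implies a bound in $L^qL^r$, $r\geq r_0$, with the extra factor
\begin{equation}\label{bern}
(\gamma^{1/2}h^{-d})^{\frac1{r_0}-\frac1r}.
\end{equation}
The same argument with $P_1=P$ shows that a lossless estimate for $(q,r_0)$ implies one for $(q,r)$. In particular the pairs $(\infty,r)$ are lossless, and we may assume that $h$ is small.

\subsection{Strichartz inequalities over one period}

\begin{prop}\label{period}
Let $(q,r_0)$ be sharp, with $r_0<\infty$, and let $r\geq r_0$. If $f\in\cH_\gamma$ and $I$ is an interval of length at most $\gamma^{1/2}$, then
\[
\|e^{it\sqrt P}f\|_{L^q(I,L^r)}\lesssim\gamma^{\frac12(\frac1{r_0}-\frac1r)}h^{-\beta}\|f\|_2 .
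\]
\end{prop}

\begin{proof}
By \eqref{bern} we may take $r=r_0$, and then $0\leq\beta<1$. We may also assume that $\|f\|_2=1$ and that finitely many $f_k$ are nonzero. Let $v=(i\sqrt P)^{-1}u$, so that $\partial_tv=u$. The expansion \eqref{expand} defines $v$ for $x<0$ as well, and $v$ still solves the wave equation there.

The function $e_k^2+(\partial_xe_k)^2/(\rho^2(a_k-x))$ is nondecreasing for $x\leq0$ and equals $1/a_k$ at $x=0$. Hence
\[
|\partial_x^je_k|\lesssim a_k^{-1/2}(\gamma^{1/2}/h)^j,\qquad -\gamma/2\leq x\leq0,\quad j\leq2 .
\]
For fixed $\rho$, the $a_k$ that occur in $f$ are all comparable to one number $a\gtrsim\gamma$, and $a^{-1}\sqrt{a(1+a)}\lesssim\gamma^{-1/2}$. Let $\tilde I$ be concentric with $I$ and of length $3\gamma^{1/2}$. Ingham's inequality \eqref{ingham} and Plancherel's theorem give
\[
\|\partial_x^j\partial_{t,y}^\alpha v\|_{L^2(\tilde I\times[-\gamma/2,0]\times\R^{d-1})}\lesssim\gamma^{1/4}(\gamma^{1/2}/h)^jh^{1-|\alpha|},\qquad j\leq2 .
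\]
Put $w=\phi(t)\chi(x)v$. Here $\phi=1$ on $I$ and is supported in $\tilde I$, with $\phi^{(j)}=O(\gamma^{-j/2})$, while $\chi=1$ for $x\geq0$ and $\chi=0$ for $x\leq-\gamma/2$, with $\chi^{(j)}=O(\gamma^{-j})$. Then
\[
F:=(\partial_t^2-\Delta_D)w=\chi(2\phi'\partial_tv+\phi''v)-\phi(2\chi'\partial_xv+\chi''v).
\]
We use the preceding bound for $x<0$, conservation of energy for $x>0$, and $h\lesssim\gamma^{3/2}$. This yields
\[
\|F\|_{L^1L^2}+h\|(\partial_xF,\sqrt{1+x}\,\nabla_yF)\|_{L^1L^2}\lesssim1 .
\]
Near the slab $j\leq x\leq j+1$, $j\geq0$, the dilation $y=\sqrt{1+j}\,\tilde y$ turns $\Delta_D$ into $\partial_x^2+\frac{1+x}{1+j}\Delta_{\tilde y}$. By finite speed of propagation, \eqref{free} applies uniformly in $j$, with $F$ cut off to a neighborhood of the slab. Undoing the dilation gives a factor $(1+j)^{-(d-1)\sigma/2}\leq1$. Since $q,r\geq2$, we can sum over $j$ in $\ell^2$. Interpolating $H^\beta$ between $L^2$ and $H^1$, we get $\|\partial_tw\|_{L^q(I,L^r(\Omega))}\lesssim h^{-\beta}$.
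\end{proof}

As $\gamma_0$ is fixed, Proposition \ref{period} controls $f^{\gamma_0}$ on all of $[0,1]$. In the rest of this section $\gamma<\gamma_0$.

\subsection{Dispersive estimates}

Let $\psi\in C_0^\infty(\frac14,4)$ be real and equal to $1$ on $[\frac13,2]$. Define $Tf$ by inserting $\psi(h\rho)\psi(a_k/\gamma)$ in \eqref{expand}, so that $Tf^\gamma=e^{it\sqrt P}f^\gamma$. By \eqref{airy} and a dyadic partition of unity,
\[
Ai(-z)=\sum_\nu e^{\frac23i\varsigma z^{3/2}}\cA_\nu(z),\qquad \nu=(b,\varsigma),\quad b=2^jh^{2/3},\quad j\geq0 .
\]
For $j=0$ we have $\varsigma=0$, and $\cA_\nu$ is a Schwartz function supported in $z\leq2$. For $j\geq1$ we have $\varsigma=\pm1$, the function $\cA_\nu$ is supported in $[2^{j-1},2^{j+1}]$, and $|\cA_\nu^{(l)}|\lesssim2^{-j(l+1/4)}$. Taking $z=\rho^{2/3}(a_k-x)$, we obtain decompositions $e_k=\sum e_k^\nu$ and $T=\sum T_\nu$, in which $b\lesssim\gamma$ measures the distance to the caustic. We set
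\[
\mu=b/\gamma,\qquad\Lambda=b^{3/2}/h,
\]
and use primes for the quantities attached to a second index $\nu'$.

We have $|e_k^\nu|\lesssim(\gamma b)^{-1/4}\jb{(a_k-x)/b}^{-2}$. By \eqref{ingham}, for $|I|\leq\gamma^{1/2}$,
\begin{equation}\label{L2}
\|T_\nu f\|_{L^2(I\times\Omega)}\lesssim b^{1/4}\|f\|_2 .
\end{equation}
Up to a constant, the kernel of $T_\nu T_{\nu'}^*$ is $K^{\nu\nu'}(t-t',x,x',y-y')$, where
\begin{gather*}
K^{\nu\nu'}(t,x,x',y)=\int S(\rho|y|)\,\cK_\rho^{\nu\nu'}(t,x,x')\rho^{d-2}d\rho,\\
\cK_\rho^{\nu\nu'}=\sum_ke^{it\tau_k}\psi^2(h\rho)\psi^2(a_k/\gamma)e_k^\nu(x)\overline{e_k^{\nu'}(x')}.
\end{gather*}
Here $S$ is the Fourier transform of the measure on $\mathbb S^{d-2}$. For $z\geq1$ it has the form $\sum_\pm e^{\pm iz}s_\pm(z)$, with symbols $s_\pm$ of order $-\frac{d-2}2$. The $a_k$ have spacing $\sim h\gamma^{-1/2}\lesssim h^{2/3}$, so
\begin{equation}\label{trivial}
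|\cK_\rho^{\nu\nu'}|\lesssim h^{-1}(bb')^{-1/4}\min(b,b').
\end{equation}
The formula \eqref{poisson} turns $\cK_\rho^{\nu\nu'}$ into a sum over reflections:
\begin{equation}\label{refl}
\cK_\rho^{\nu\nu'}=h^{-1}(bb')^{-1/4}\sum_{N\in\mathbb Z}\int e^{i\rho\Phi(a)-iNL(\rho^{2/3}a)}m(a,\rho,x,x')\,da,
\end{equation}
where
\[
\Phi(a)=t\sqrt{1+a}+\tfrac23p^3+\tfrac23p'^3,\qquad p=\varsigma\sqrt{a-x},\qquad p'=-\varsigma'\sqrt{a-x'} .
\]
The amplitude $m$ is supported in $a\sim\gamma$, $\rho\sim1/h$, and
\[
|\partial_a^j\partial_\rho^lm|\lesssim\min(b,b')^{-j}h^l\jb{(a-x)/b}^{-2}\jb{(a-x')/b'}^{-2}.
\]
For large $\lambda$, the $a$-derivative of the phase in \eqref{refl} is
\begin{equation}\label{dphase}
\rho\Big(\frac t{2\sqrt{1+a}}+p+p'-2N\sqrt a\,(1+O(\lambda^{-2}))\Big).
\end{equation}

\begin{lemma}\label{short}
For $|t|\leq\gamma^{1/2}/2$ we have $|\cK_\rho^{\nu\nu}|\lesssim h^{-1}b^{1/2}\jb{bt/h}^{-1/2}\jb{t/b^{1/2}}^{-2}$.
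\end{lemma}

\begin{proof}
If $\lambda$ is bounded, then $b\sim\gamma\sim h^{2/3}$ and \eqref{trivial} suffices. Let $\lambda$ be large. Since $\nu=\nu'$, we have $|p+p'|\leq\sqrt a$. For $N\neq0$ the derivative \eqref{dphase} is therefore of size $|N|\gamma^{1/2}/h$, and integration by parts bounds the integral by $b(|N|b\gamma^{1/2}/h)^{-3}$. This is acceptable, because $b\gamma^{1/2}/h\gtrsim1+b|t|/h+|t|/b^{1/2}$.

Let $N=0$. If $\varsigma=0$, or if $|t|\geq Cb^{1/2}$ with $C$ large, then $|\Phi'|\sim|t|$ and the integral is $O(b\jb{bt/h}^{-3})$. This is acceptable, because $b/h\geq b^{-1/2}$. In the remaining case put $E=|t|+|x-x'|b^{-1/2}$ and note that $|p+p'|\sim|x-x'|b^{-1/2}$. We have
\[
\Phi'=\frac t{2\sqrt{1+a}}+(p+p'),\qquad -2|pp'|\Phi''=\frac{|pp'|}{1+a}\cdot\frac t{2\sqrt{1+a}}+(p+p').
\]
As $|pp'|\leq a\leq\frac12$, it follows that $|\Phi'|+b|\Phi''|\gtrsim E$. Also $|\Phi^{(j)}|\lesssim Eb^{1-j}$ for $j\geq1$. Van der Corput's lemma, on boundedly many subintervals, bounds the integral by $b\jb{bE/h}^{-1/2}$.
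\end{proof}

Denote by $D(t)=h^{-d}(h/|t|)^{(d-1)/2}$ the free dispersive bound.

\begin{lemma}\label{disp}
Let $\gamma^{1/2}/2\leq|t|\leq2$ and $b'\leq b$.
\begin{enumerate}
\item If $|y|\leq|t|/4$, then $K^{\nu\nu'}=O(h^\infty)$. Hence, for all $y$,
\begin{equation}\label{transverse}
|K^{\nu\nu'}|\lesssim h^{2-d}(h/|t|)^{\frac{d-2}2}\int|\cK_\rho^{\nu\nu'}|\,d\rho+O(h^\infty).
\end{equation}
\item There is a large constant $C_0$ such that $|K^{\nu\nu'}|\lesssim D(t)(\mu\mu')^{-1/4}$ whenever $|t|\geq C_0\gamma b'^{-1/2}$. If $\Lambda'$ is bounded, this holds without the condition on $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We integrate in $\rho$ for each of the $O(\lambda)$ values of $k$. At fixed $k$,
\[
\partial_\rho\big(\rho\Phi(a_k)\big)=\Phi-\tfrac23a_k\Phi',\qquad\partial_\rho^2\big(\rho\Phi(a_k)\big)=\frac{2a_k}{9\rho}(2a_k\Phi''-\Phi').
\]
The first expression equals $t(1+O(\gamma))$. If $|y|\leq|t|/4$, write $S$ as an integral over the sphere: the total phase then has a $\rho$-derivative of size $|t|$. Each further $\rho$-derivative, of this quantity or of the amplitude, costs at most $Ch\gamma/b'\lesssim h^{1/3}\gamma$. Each integration by parts thus gains $h^{1/3}$, and (1) follows.

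For (2) we may assume $|y|>|t|/4$. We have
\[
2a\Phi''-\Phi'=-\frac{t(1+2a)}{2(1+a)^{3/2}}+O(\gamma b'^{-1/2}),
\]
so the second derivative of the phase is $\gtrsim h\gamma|t|$ in absolute value. The supremum and the total variation of the amplitude are $O(h^{2-d}(h/|t|)^{(d-2)/2}\gamma^{-1/2}(bb')^{-1/4})$. By van der Corput's lemma we multiply this by $(h\gamma|t|)^{-1/2}$, and then by $\lambda$, which gives the claim. Finally, if $|t|\leq C_0\gamma b'^{-1/2}$, then \eqref{trivial} and \eqref{transverse} give the same bound multiplied by $\Lambda'^{1/2}$.
\end{proof}

\begin{rmq}\label{weight}
Both lemmas remain true when the kernels are multiplied by $\jb{x/\gamma}\jb{x'/\gamma}$. Indeed $e_k^\nu$ is supported in $x\leq4\gamma$ if $\varsigma\neq0$, and if $\varsigma=0$ the weight is absorbed by the rapid decay of $\cA_\nu$.
\end{rmq}

\section{Waves concentrating on a caustic}\label{counter}

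The necessity part of Theorem \ref{main} is contained in the next statement.

\begin{prop}\label{lower}
Let $h$ be small.
\begin{enumerate}
\item If $d=2$, then $C(h)\gtrsim h^{-\frac53\sigma+\frac1{6q}}=h^{-\beta-(\frac5{6q}-\frac\sigma3)}$.
\item If $d\geq3$, then $C(h)\gtrsim h^{-\frac{d+1}2\sigma-\frac29(\frac14-\frac1r)}$. For $r=4$ there is an extra factor $|\log h|^{1/4}$.
\item If $d=3$ and $\frac1q=\sigma>0$, then $C(h)\gtrsim h^{-\beta}|\log h|^{1/q}$.
\end{enumerate}
\end{prop}

\subsection{Choice of the data}

Let $v=\frac23\gamma^{3/2}$, $\lambda=\gamma^{3/2}/h$ and $\eta=(\eta_1,\eta')$. In this section $G,G',G''$ are evaluated at $v$. We describe a mode by its deviation $n=\kappa_k-v\rho$ from the height $\gamma$. Its phase will contain the quadratic form $G''n^2+G|\eta'|^2$, which is indefinite when $d\geq3$ and vanishes on the line $\eta'=(cn,0,\dots,0)$, where $c=(|G''|/G)^{1/2}\sim1/\gamma$. Fix a small $\eps>0$. We use two choices of $\gamma$ and of a set $Z$ of pairs $(n,\eta')$.
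\begin{itemize}
\item[(A)] $d\geq2$, $\gamma=h^{1/3}$, $Z=\{|n|\leq\eps\lambda^{1/3},\ |\eta_j|\leq h^{-1/2}\text{ for }j\geq2\}$.
\item[(B)] $d\geq3$, $\gamma=h^{4/9}$, $Z=\{|n|\leq\eps\lambda^{1/3},\ |\eta_2-cn|\leq\eps c,\ |\eta_j|\leq h^{-1/2}\text{ for }j\geq3\}$.
\end{itemize}
Choice (A) is a variant of the packet of \cite{ilp21b}, while (B) follows the null line. In case (A) we have $\gamma^{-2}\lambda^{2/3}=1/h$, and in case (B) we have $c^2\lambda^{1/3}\sim1/h$. So in both cases
\begin{equation}\label{quad}
G''n^2+G|\eta'|^2=O(1/h)\quad\text{and}\quad|\eta'|\lesssim h^{-5/9}\quad\text{on }Z .
\end{equation}
Define
\[
u(t,x,y)=\sum_{v/h\leq\kappa_k\leq(1+\eps)v/h}\ \int_Ze^{i(t\tau_k+y\cdot\eta)}Ai(\rho^{2/3}(x-a_k))\,dn\,d\eta',
\]
where $\rho=(\kappa_k-n)/v$ and $\eta_1=(\rho^2-|\eta'|^2)^{1/2}$. The sum has about $\eps\lambda$ terms, and $h\rho=1+O(\eps)$. Thus $u=e^{it\sqrt P}f$ exactly, with $f=1_{[1/2,2]}(h\sqrt P)f$. Since $|dn/d\eta_1|\sim v\sim\lambda h$ and $\|Ai(\rho^{2/3}(\cdot-a_k))\|_{L^2(\R_+)}^2\sim h^{2/3}\lambda^{1/3}$, we have, for fixed $\eps$,
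\begin{equation}\label{mass}
\|f\|_2^2\sim h^{5/3}\lambda^{7/3}|Z| .
\end{equation}

\subsection{Size of the solution}

For $0\leq t\leq\eps$ write $tG'=2N+\theta$, with $N\in\mathbb Z$ and $|\theta|\leq1$.

\begin{lemma}\label{peak}
Let $x=\gamma-b$. Assume either that $|b|\leq\eps h^{2/3}$, and set $\xi=0$, or that $\eps^{-2}h^{2/3}\leq b\leq\gamma/4$, and set $\xi=(b/\gamma)^{1/2}$. In case (A) assume also that $|\theta+\xi|\leq\lambda^{-1/3}$. If $\eps$ is small enough, then for small $h$
\[
\sup_y|u(t,x,y)|\gtrsim\lambda|Z|\,\jb{bh^{-2/3}}^{-1/4}.
\]
\end{lemma}

\begin{proof}
Take $y_1=-tG+2Nv-v\xi^3$. Take $y'=0$ in case (A), and $y'=(-(\theta+\xi)/c,0,\dots,0)$ in case (B). In both cases $(\theta+\xi)n+y'\cdot\eta'=O(\eps)$ on $Z$. By \eqref{G}, \eqref{quad} and $|N|\lesssim\gamma^{-1/2}$,
\begin{align*}
\tau_k&=\rho\,G(v+n/\rho)=G\rho+G'n+G''n^2/(2\rho)+O(h/\gamma^2),\\
y_1\eta_1&=y_1\rho+tG|\eta'|^2/(2\rho)+O(h^{1/3}),\\
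2Nv\rho&=2N\kappa_k-2Nn\equiv-\tfrac\pi2N-2Nn+O(h/\gamma^2)\pmod{2\pi}.
\end{align*}
Since $h/\gamma^2\to0$ and $t\leq\eps$, we obtain
\[
t\tau_k+y\cdot\eta\equiv-\tfrac\pi2N-\varphi+O(\eps)\pmod{2\pi},\qquad\varphi=v\rho\xi^3+n\xi .
\]
Moreover $a_k-\gamma=n/(\rho\gamma^{1/2})+O(h^2n^2\gamma^{-2})=O(\eps h^{2/3})$. If $\xi=0$, the Airy factor is $Ai(0)+O(\eps)$ and we are done.

Otherwise Taylor's formula gives $\frac23\rho(a_k-x)^{3/2}=\varphi+O(\eps)$. By \eqref{airy} the integrand equals
\[
\frac{e^{-i\pi N/2-i\pi/4}}{2\sqrt\pi}\Big(\frac{h^{2/3}}b\Big)^{1/4}\big(1+ie^{-2i\varphi}+O(\eps)\big).
\]
Now $v\rho=\kappa_k-n$. Up to $O(1)$, the sum of $e^{-2i\varphi}$ over $k$ is therefore a geometric sum with ratio $e^{-2\pi i\xi^3}$, where $\xi^3\leq\frac18$. It is $O(\xi^{-3})=O(\eps^3\lambda)$, which is small compared with the number of terms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
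The variable $\eta'$ stays in a box of volume $\sim V$, where
\[
\text{(A)}\quad V=h^{-\frac{d-2}2},\ \ |Z|\sim\lambda^{1/3}V;\qquad\qquad\text{(B)}\quad V=h^{-\frac59-\frac{d-3}2},\ \ |Z|\sim V .
\]
Bernstein's inequality gives $\|u(t,x,\cdot)\|_{L^r}\gtrsim(h/V)^{1/r}\sup_y|u(t,x,y)|$. We combine this with \eqref{mass} and Lemma \ref{peak}.

In case (B), integration over $|b|\leq\eps h^{2/3}$ gives, for all $t\leq\eps$,
\[
\|u(t)\|_r/\|f\|_2\gtrsim\lambda^{-1/6}V^\sigma h^{-5\sigma/3}=h^{-\frac{d+1}2\sigma-\frac29(\frac14-\frac1r)}.
\]
For $r=4$ we integrate instead over $\eps^{-2}h^{2/3}\leq b\leq\gamma/4$, and $\int db/b\sim|\log h|$. This proves (2).

In case (A) we get
\[
\|u(t)\|_r/\|f\|_2\gtrsim V^\sigma h^{-5\sigma/3}\jb{\lambda^{1/3}\theta}^{-\sigma}
\]
when $|\theta|\leq\lambda^{-1/3}$, and also when $-\frac14\leq\theta\leq-\eps^{-1}\lambda^{-1/3}$. In the second range we use the $x$ for which $0\leq\theta+\xi\leq\lambda^{-1/3}$. They fill an interval of length $\sim h^{2/3}\lambda^{1/3}|\theta|$, on which $b\sim h^{2/3}(\lambda^{1/3}\theta)^2$. As $t$ runs over $[0,\eps]$, the number $\theta$ runs over $[-1,1]$ many times at constant speed, and $\lambda^{-1/3}=h^{1/6}$. The first range gives (1). If $q\sigma=1$, the second range gives $\int\jb{\lambda^{1/3}\theta}^{-1}d\theta\sim h^{1/6}|\log h|$, and hence (3).
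\end{proof}

\section{Strichartz estimates over many reflections}\label{long}

Let $\gamma<\gamma_0$ and cover $[0,1]$ by consecutive intervals of length $\gamma^{1/2}/2$. Given two of them, $I$ and $J$, let $\|R\|_{q,r}$ be the norm of an operator $R$ from $L^{q'}(J,L^{r'})$ to $L^q(I,L^r)$. We use two elementary facts. First, these norms can be interpolated in $(1/q,1/r)$. Second, if each interval occurs in at most $n$ pairs of some family of pairs $(I,J)$, then that family contributes at most
\begin{equation}\label{young}
n^{2/q}\max\|R\|_{q,r}
\end{equation}
to the norm of $R$ on $[0,1]$.

\subsection{Dimension two}

\begin{prop}\label{two}
Let $d=2$ and $t_*=\gamma b^{-1/2}$. For $\|f\|_2=1$,
\[
\|\jb{x/\gamma}T_\nu f\|_{L^5([0,1],L^\infty)}\lesssim h^{-\frac45}\min(t_*,t_*^{-1})^{\frac1{20}},\qquad
\|\jb{x/\gamma}T_\nu f\|_{L^4([0,1],L^\infty)}\lesssim h^{-\frac{19}{24}}\Lambda^{-\frac1{30}}.
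\]
\end{prop}

\begin{proof}
By Remark \ref{weight} we may ignore the weight. Let $R=T_\nu T_\nu^*$. Lemma \ref{short} and Young's inequality bound $\|R\|_{q,\infty}$ for $I=J$, and the Cauchy--Schwarz inequality extends the bounds to all pairs:
\[
\|R\|_{2,\infty}\lesssim h^{-3/2}b^{1/4},\quad\|R\|_{4,\infty}\lesssim h^{-3/2}\log^{1/2}(2+\Lambda),\quad\|R\|_{5,\infty}\lesssim h^{-8/5}b^{1/10}.
\]
For the pairs at distance at most $C_0t_*$ we apply \eqref{young} with $n\sim\min(1,t_*)\gamma^{-1/2}$. For $q=5$ we get $h^{-8/5}\min(t_*,t_*^{-1})^{1/5}$. For $q=4$ we use $\min(1,t_*)\leq t_*^{1/2}$ and get $h^{-3/2}b^{-1/8}\log^{1/2}(2+\Lambda)$.

The other pairs exist only if $t_*\lesssim1$. At distance $\sim t_0$, Lemma \ref{disp} gives $\|R\|_{\infty,\infty}\lesssim h^{-3/2}(\gamma/(t_0b))^{1/2}$. We interpolate with the bound on $\|R\|_{2,\infty}$ and apply \eqref{young} with $n\sim t_0\gamma^{-1/2}$. The result is
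\[
h^{-3/2}\,t_0^{\frac3q-\frac12}\,b^{\frac3{2q}-\frac12}\,\gamma^{\frac12-\frac2q}.
\]
The sum over dyadic $t_0\lesssim1$ is $O(h^{-8/5}\Lambda^{-1/10}t_*^{1/10})$ for $q=5$, and $O(h^{-3/2}b^{-1/8})$ for $q=4$. It remains to note that $h^{-3/2}b^{-1/8}=h^{-19/12}\Lambda^{-1/12}$.
\end{proof}

\subsection{Higher dimensions: the case $r<4$}

From now on $d\geq3$ and $t_0=\operatorname{dist}(I,J)\geq\gamma^{1/2}/2$. Put $M=t_0\gamma^{-1/2}$, which counts the reflections between $J$ and $I$, and
\[
[R]_{q,r}=\gamma^{-1/q}D(t_0)^{-2\sigma}\|R\|_{q,r}.
\]
Thus $[R]_{q,r}\lesssim1$ is the behavior of the free space. By H\"older's inequality, $[R]_{q,r}\lesssim[R]_{q_1,r}$ for $q\leq q_1$. By \eqref{L2} and Lemma \ref{disp},
\begin{equation}\label{basic}
[T_\nu T_{\nu'}^*]_{2,2}\lesssim(\mu\mu')^{1/4},\qquad[T_\nu T_{\nu'}^*]_{\infty,\infty}\lesssim(\mu\mu')^{-1/4}.
\end{equation}
The first bound always holds. The second holds if $M\geq C_0\min(\mu,\mu')^{-1/2}$, or if $\min(\Lambda,\Lambda')$ is bounded.

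\begin{prop}\label{small}
If $2\leq r<4$, then $[TT^*]_{r,r}\lesssim1$.
\end{prop}

\begin{proof}
Since $\frac1r-\sigma>0$ and $\mu,\mu'\lesssim1$ are dyadic, it suffices to prove that
\begin{equation}\label{pair}
[T_\nu T_{\nu'}^*]_{r,r}\lesssim(\mu\mu')^{\frac12(\frac1r-\sigma)}.
\end{equation}
This follows by interpolation when both bounds in \eqref{basic} hold. Taking adjoints and complex conjugates, we may therefore assume that $b'\leq b$, that $I$ lies to the right of $J$, that $\Lambda'$ is large, and that
\begin{equation}\label{fewM}
M\leq C_0\mu'^{-1/2}\lesssim\lambda^{1/3}.
\end{equation}
In particular $\lambda$ is large and $\varsigma,\varsigma'\neq0$.

\emph{Step 1: the number of reflections.} Let $N_0(a)=t_0/(4\sqrt{a(1+a)})$. For $t\in I-J$, the derivative \eqref{dphase} equals
\[
2\rho\sqrt a\,\big(N_0(a)-N+O(1+|N|\lambda^{-2})\big).
\]
Insert in \eqref{refl} a smooth cutoff $\chi(N-N_0(a))$, where $\chi$ has compact support and equals $1$ on a large interval. Call $\cK^0_\rho$ the result and $K^0$ the corresponding full kernel. By \eqref{L},
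\[
\cK_\rho^0=h^{-1}(bb')^{-1/4}\sum_N\int e^{i\rho\Phi_N(a)}m_N\,da,\qquad\Phi_N=\Phi-\tfrac43Na^{3/2}.
\]
On the support of $m_N$ we have $N=N_0(a)+O(1)$, hence $|N|\lesssim\lambda$. So the factor $e^{iNB(\rho a^{3/2})}$, which is included in $m_N$, does not affect the bounds $|\partial_\rho^lm_N|\lesssim h^l$. Also $\Phi_N=t(1+O(\gamma))$. Integration by parts in $\rho$ gives, for every $l$,
\begin{equation}\label{rho}
\Big|\int S(\rho|y|)e^{i\rho\Phi_N}m_N\rho^{d-2}d\rho\Big|\lesssim_l h^{1-d}(h/t_0)^{\frac{d-2}2}\jb{(\Phi_N(a)-|y|)/h}^{-l}.
\end{equation}

In $\cK_\rho^{\nu\nu'}-\cK_\rho^0$ we integrate by parts in $a$. Each derivative costs at most $C(1/b'+M/\gamma)\lesssim h^{-2/3}$, so each integration gains $\lambda^{-1/3}|N-N_0(a)|^{-1}$. The difference is thus $O(h^{-1}\gamma^{1/2}\lambda^{-\infty})$, and it is supported in $x,x'\leq4\gamma$. By Plancherel's theorem in $y$, its norm $[\cdot]_{2,2}$ is $O(\lambda^{-\infty})$. So is its norm $[\cdot]_{\infty,\infty}$. Indeed, for $|y|\geq t_0/4$ we use the decay of $S$, and for $|y|\leq t_0/4$ both $K^{\nu\nu'}$ and $K^0$ are $O(h^\infty)$, by Lemma \ref{disp} and \eqref{rho}. As $\mu,\mu'\gtrsim\lambda^{-2/3}$, it remains to prove \eqref{pair} for $K^0$.

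\emph{Step 2: decomposition near the caustics.} The phase $\Phi_N$ depends on $t$ only through the term $ts$, where $s=\sqrt{1+a}$. Hence
\[
Q_N:=\partial_s^2\Phi_N=2(1+a)\Big(\frac1p+\frac1{p'}\Big)+2(p+p')-\frac{4N(1+2a)}{\sqrt a}
\]
does not depend on $t$ or $\rho$. Write $K^0=\sum_{j\geq0}K_j$. In $K_0$ we restrict the integral to $|Q_N|\geq M\gamma^{-1/2}$, and in $K_j$, $j\geq1$, to $2^{-j}\leq|Q_N|\gamma^{1/2}/M<2^{1-j}$. The set $Q_N=0$ has measure zero. We claim that
\begin{equation}\label{Kj}
[K_j]_{2,2}\lesssim2^{-j/2}(\mu\mu')^{1/4},\qquad[K_j]_{\infty,\infty}\lesssim2^{j/2}(\mu\mu')^{-1/4}.
\end{equation}
Interpolating and summing over $j$ then gives \eqref{pair}.

\emph{Step 3: the $L^2$ bound.} For fixed $\rho$, the operator is a convolution in $t$, defined on all of $\R$. Its Fourier multiplier at $\tau=\rho s$ is an operator on $L^2_x$, whose kernel is $O((bb')^{-1/4})$ and is supported in a set $E$ of pairs $(x,x')$. Only boundedly many $N$ contribute for a given $s$. We always have $|E|\lesssim bb'$. Moreover $|\partial_{x'}Q_N|\sim b'^{-3/2}$. By \eqref{fewM}, for $j\geq1$,
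\[
|E|\lesssim b\cdot b'^{3/2}2^{-j}M\gamma^{-1/2}\lesssim2^{-j}bb' .
\]
The Hilbert--Schmidt norm of the multiplier is therefore $O(2^{-j/2}(bb')^{1/4})$. Plancherel's theorem in $(t,y)$ gives the first bound in \eqref{Kj}.

\emph{Step 4: the pointwise bound.} Fix $t,x,x',y$. For each $N$, the set of $s$ selected in $K_j$ belongs to a fixed semialgebraic family, so it is a union of boundedly many intervals. By \eqref{vdc}, the integral of $\jb{(\Phi_N-|y|)/h}^{-2}$ over this set is $O((2^jh\gamma/t_0)^{1/2})$. Next, on the support of $m_N$,
\[
\Phi_N(a)=t-t_0+t_0\,g(a)+O(\gamma^{3/2}),\qquad g(a)=\sqrt{1+a}-\frac a{3\sqrt{1+a}} .
\]
Here $g'\sim1$, while $|N_0'|\sim t_0\gamma^{-3/2}$. So the values taken by $\Phi_N$ and $\Phi_{N'}$ differ by $\gtrsim\gamma^{3/2}|N-N'|$ as soon as $|N-N'|$ is large. Since $\gamma^{3/2}\gtrsim h$, we get
\[
\sum_N\sup_a\jb{(\Phi_N(a)-|y|)/h}^{-2}\lesssim1 .
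\]
Now \eqref{rho} with $l=4$ gives
\[
|K_j|\lesssim h^{-d}(h/t_0)^{\frac{d-2}2}(bb')^{-1/4}(2^jh\gamma/t_0)^{1/2}=2^{j/2}D(t_0)(\mu\mu')^{-1/4}.\qedhere
\]
\end{proof}

\subsection{Higher dimensions: the case $r>4$}

The transverse variables multiply $\cK_\rho$ by a phase that may destroy its oscillation, as case (B) shows. We therefore need a bound for $|\cK_\rho|$, and we get it from a Hilbert--Schmidt argument. Schatten norms enter Strichartz estimates in a related way in \cite{fs}.

\begin{lemma}\label{HS}
We have $[T_\nu T_{\nu'}^*]_{4,\infty}\lesssim M^{1/2}\big(\log(2+\Lambda)\log(2+\Lambda')\big)^{1/4}$.
\end{lemma}

\begin{proof}
Take test functions of norm $1$ in $L^{4/3}(I,L^1)$ and $L^{4/3}(J,L^1)$. Let $F_1(t,x)$ and $F_2(t',x')$ be the integrals of their absolute values in the $y$ variables. By \eqref{transverse}, it suffices to show for each $\rho$ that
\begin{equation}\label{HS1}
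\iint|\cK_\rho^{\nu\nu'}(t-t',x,x')|F_1F_2\lesssim h^{-1/2}\big(\log(2+\Lambda)\log(2+\Lambda')\big)^{1/4}.
\end{equation}
Let $g_i(t)=\int F_i\,dx$ and $d\pi_i=g_i^{-1/3}F_i\,dx\,dt$. Then $\int g_i^{1/3}F_i=1$, and the time marginal $g_i^{2/3}$ of $\pi_i$ has norm $1$ in $L^2$. By the Cauchy--Schwarz inequality, the square of the left side of \eqref{HS1} is at most $\iint|\cK_\rho^{\nu\nu'}|^2d\pi_1d\pi_2$.

Now $\cK_\rho^{\nu\nu'}(t-t',x,x')$ is the scalar product in $\ell^2$ of $w_\nu(t,x)$ and $w_{\nu'}(t',x')$, where $w_\nu=(\psi(h\rho)\psi(a_k/\gamma)e^{it\tau_k}e_k^\nu(x))_k$. The last integral thus equals $\operatorname{tr}(W_1W_2)$, where $W_1=\int w_\nu w_\nu^*\,d\pi_1$ and $W_2=\int w_{\nu'}w_{\nu'}^*\,d\pi_2$. It is at most $\|W_1\|_{HS}\|W_2\|_{HS}$. By Young's inequality and Lemma \ref{short},
\[
\|W_1\|_{HS}^2=\iint|\cK_\rho^{\nu\nu}|^2d\pi_1d\pi_1\leq\int_{|t|\leq\gamma^{1/2}/2}\sup_{x,x'}|\cK_\rho^{\nu\nu}|^2dt\lesssim h^{-1}\log(2+\Lambda).
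\]
The same holds for $W_2$ with $\Lambda'$.
\end{proof}

\begin{prop}\label{large}
Let $2\leq q<4<r\leq\infty$. Put $\vartheta=1-\frac4r$ and $X=M\lambda^{-2/3}=t_0h^{2/3}\gamma^{-3/2}$. Then
\[
[TT^*]_{q,r}\lesssim(t_0^3/h)^{\vartheta/9}\min(X,X^{-1})^{\vartheta/12}.
\]
\end{prop}

\begin{proof}
Note that $(t_0^3/h)^{1/9}=\lambda^{1/3}X^{1/3}$, that $M^{1/2}=\lambda^{1/3}X^{1/2}$, and that $(\mu\mu')^{-1/4}=\lambda^{1/3}(\Lambda\Lambda')^{-1/6}$.

Suppose that $M\geq C_0\lambda^{1/3}$. Then both bounds in \eqref{basic} hold for all $\nu,\nu'$, so $[T_\nu T_{\nu'}^*]_{4,4}\lesssim1$. We bound $[T_\nu T_{\nu'}^*]_{4,\infty}$ by \eqref{basic} if $X\geq1$. If $X\leq1$ we take the geometric mean of \eqref{basic} and Lemma \ref{HS}, with weights $\frac16$ and $\frac56$. In both cases
\[
[T_\nu T_{\nu'}^*]_{4,\infty}\lesssim(t_0^3/h)^{1/9}\min(X,X^{-1})^{1/12}(\Lambda\Lambda')^{-1/40}.
\]
We interpolate between $(4,4)$ and $(4,\infty)$ and sum over $\nu,\nu'$.

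Suppose now that $M\leq C_0\lambda^{1/3}$, so that $X\lesssim\lambda^{-1/3}$. Lemma \ref{HS} gives $[TT^*]_{4,\infty}\lesssim M^{1/2}\log^3(2+\lambda)$. Interpolate with Proposition \ref{small} at an exponent $r_0\in(q,4)$. The resulting time exponent is at least $r_0$. If $r_0$ is close enough to $4$, we get
\[
[TT^*]_{q,r}\lesssim\big(M^{1/2}\log^3(2+\lambda)\big)^{1-r_0/r}\lesssim M^{\vartheta/2}\lambda^{\vartheta/36}\lesssim(t_0^3/h)^{\vartheta/9}X^{\vartheta/12}.\qedhere
\]
\end{proof}

\section{End of the proof of Theorem \ref{main}}\label{end}

In view of Proposition \ref{lower}, only the upper bounds remain.

\subsection{The case $d=2$}

By interpolation with the pairs $(\infty,2)$ and $(\infty,\infty)$, it suffices to treat $(5,\infty)$ with no loss and $(4,\infty)$ with loss $\frac1{24}$. Proposition \ref{period} handles $f^{\gamma_0}$; for $q=4$ we apply it with the exponent $\frac{24}5$ and use H\"older's inequality.

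For $\gamma<\gamma_0$, let $u_\gamma$ be the sum of the $T_\nu f^\gamma$ with $b\leq c\gamma$, where $c$ is small. It is supported in $x\geq\gamma/8$. The bounds of Proposition \ref{two} are summable in $b$, so
\[
\|\jb{x/\gamma}u_\gamma\|_{L^qL^\infty}\lesssim h^{-\beta-\delta_2}\|f^\gamma\|_2 .
\]
Since $\sum_{\gamma\leq8x}\jb{x/\gamma}^{-1}\lesssim1$, we have $\|\sum u_\gamma(t)\|_\infty^q\lesssim\sum\|\jb{x/\gamma}u_\gamma(t)\|_\infty^q$. We integrate in $t$ and use $\sum\|f^\gamma\|_2^q\leq\|f\|_2^q$. For each $\gamma$ there remain boundedly many pieces, with $b\sim\gamma$. For these $t_*\sim\gamma^{1/2}$ and $\Lambda\sim\lambda$, so the bounds of Proposition \ref{two} are summable in $\gamma$.

\subsection{The case $d\geq3$, $r>4$}

Define $q_0\in[2,4)$ by
\[
\frac1{q_0}=\min\Big(\frac12,\ \frac{d-1}2\sigma-\frac29\Big(\frac14-\frac1r\Big)\Big),
\]
and first let $q=q_0$. Then $(d-1)\sigma-\frac2q\geq\frac\vartheta9$. In particular $(q,r_0)$ is sharp for some $r_0<r$. By Proposition \ref{period}, the pairs of equal or adjacent intervals contribute $O(\gamma^ch^{-2\beta})$ to the norm of $TT^*$, for some $c>0$. By \eqref{young} and Proposition \ref{large}, the pairs at distance $\sim t_0$ contribute
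\[
\lesssim h^{-2\beta}(t_0/h)^{\frac2q-(d-1)\sigma}\max[TT^*]_{q,r}\lesssim h^{-2\beta}t_0^{2\vartheta/9}\min(X,X^{-1})^{\vartheta/12}.
\]
We sum first over $\gamma$ and then over dyadic $t_0\lesssim1$. This gives $\sum_\gamma\|T\|^2_{L^2\to L^qL^r}\lesssim h^{-2\beta}$. By the Cauchy--Schwarz inequality, and Proposition \ref{period} for $f^{\gamma_0}$, the pair $(q_0,r)$ is lossless.

For $q>q_0$ we interpolate with $(\infty,r)$. For $q<q_0$, H\"older's inequality in time gives the loss $\frac1q-\frac1{q_0}=\delta_d(q,r)$.

\subsection{Sharp pairs with $d\geq4$, $r<4$}

We first show that $\|T\|_{L^2\to L^qL^r}\lesssim h^{-\beta}$, uniformly in $\gamma$. Equal or adjacent intervals are covered by Proposition \ref{period}. If $2<q\leq r$, Proposition \ref{small} gives $\|TT^*\|_{q,r}\lesssim h^{-2\beta}M^{-2/q}$ for the other pairs, and the discrete Hardy--Littlewood--Sobolev inequality concludes. This includes $q=r=\frac{2(d+1)}{d-1}$, which is less than $4$. The case $q>r$ follows by interpolation with $(\infty,2)$.

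Let now $q=2$, so that $d\geq6$. Group the non-adjacent pairs $(I,J)$ into Whitney squares. Let $\mathcal B_{t_0}$ be the part of the bilinear form of $TT^*$ that comes from the squares of side $t_0$. With $\sigma_i=\frac12-\frac1{r_i}$, we claim that
\[
|\mathcal B_{t_0}(F_1,F_2)|\lesssim h^{1-d(\sigma_1+\sigma_2)}(t_0/h)^{1-\frac{d-1}2(\sigma_1+\sigma_2)}\|F_1\|_{L^2L^{r_1'}}\|F_2\|_{L^2L^{r_2'}}
\]
for $(r_1,r_2)$ near $(r,r)$. For $2\leq r_1=r_2<4$, this follows from Proposition \ref{small} and \eqref{young}. For $r_2=2$ and $r_1<r$, it follows from the estimates just proved and H\"older's inequality on each square; the same holds with the indices exchanged. Since $r<4$, interpolation proves the claim. We replace the measure $dx\,dy$ by $h^{-d}dx\,dy$ and apply \eqref{KT}, with $2^j\sim t_0/h$. This gives the endpoint bound for $T$.

It remains to sum over $\gamma$. The operator $P_*=-\partial_x^2-x\Delta_y$ multiplies each mode by $a_k\rho^2$, which is comparable to $\gamma/h^2$ on $\cH_\gamma$. By \eqref{LP}, Minkowski's inequality and the uniform bound,
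\[
\|e^{it\sqrt P}f\|_{L^qL^r}^2\lesssim h^{-2\beta}\int_0^\infty\Big(\sum_\gamma\min\Big(\frac{s\gamma}{h^2},\frac{h^2}{s\gamma}\Big)\|f^\gamma\|_2\Big)^2\frac{ds}s\lesssim h^{-2\beta}\|f\|_2^2 .
\]

\subsection{The remaining pairs}

Let $(q,r)$ be admissible and not exceptional, with $2<r\leq4$. If $d\geq4$, then $(q,r_0)$ is sharp for some $r_0\leq r$ with $r_0<4$, and the remark after \eqref{bern} applies. If $d=3$, then $\frac1q<\sigma$. So $(\frac1q,\frac1r)$ lies on a segment joining $(0,\frac12)$ to a point $(\frac1{q_1},\frac1{r_1})$, where $r_1$ is slightly larger than $4$ and $\delta_3(q_1,r_1)=0$. We conclude by interpolation.

Finally, if $(q,r)$ is exceptional, then $(q_1,r)$ is lossless for every $q_1>q$, and H\"older's inequality gives any positive loss. This completes the proof of Theorem \ref{main}. \qed

\section{Appendix}

\subsection{Airy functions}

The function $Ai$ and its derivatives decay rapidly at $+\infty$. For $z\geq1$,
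\begin{equation}\label{airy}
Ai(-z)=\sum_\pm e^{\pm\frac23iz^{3/2}}\Psi_\pm(z),\qquad\Psi_\pm(z)=\frac{e^{\mp i\pi/4}}{2\sqrt\pi}z^{-1/4}+O(z^{-7/4}),
\end{equation}
where $\Psi_\pm$ are complex conjugate symbols of order $-\frac14$. There is a smooth increasing function $L$ (see \cite[Section 2]{ilp21b}) such that $L(\omega_k)=2\pi k$, $L'(\omega_k)=2\pi Ai'(-\omega_k)^2$, and
\begin{equation}\label{L}
L(\omega)=\tfrac43\omega^{3/2}+\tfrac\pi2-B(\omega^{3/2})\qquad(\omega\geq1),
\end{equation}
with $B$ a real symbol of order $-1$. For $\phi\in C_0^\infty(0,\infty)$, Poisson summation gives the Airy--Poisson formula
\begin{equation}\label{poisson}
\sum_{k\geq1}\frac{\phi(\omega_k)}{Ai'(-\omega_k)^2}=\sum_{N\in\mathbb Z}\int e^{-iNL(\omega)}\phi(\omega)\,d\omega .
\end{equation}

\subsection{Classical inequalities}

\emph{Ingham's inequality} \cite{ing}. If the real numbers $\tau_k$ are $g$-separated and $I$ is an interval, then
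\begin{equation}\label{ingham}
\int_I\Big|\sum c_ke^{it\tau_k}\Big|^2dt\lesssim(|I|+1/g)\sum|c_k|^2 .
\end{equation}

\emph{Van der Corput's lemma and its sublevel set form.} If $\phi$ is real and $|\phi''|\geq Q$ on an interval, then on this interval
\begin{equation}\label{vdc}
\Big|\int e^{i\phi}m\Big|\lesssim Q^{-1/2}(\|m\|_\infty+\|m'\|_1),\qquad\int\jb\phi^{-2}\lesssim Q^{-1/2}.
\end{equation}

\emph{Strichartz estimates without boundary} (\cite{kap,mss}, and \cite{kt} for $q=2$). Let $g\geq\frac14$ range over a bounded subset of $C_b^\infty(\R)$, and let $(q,r)$ be sharp with $r<\infty$. If $(\partial_t^2-\partial_x^2-g(x)\Delta_y)w=F$ on $[0,1]\times\R^d$ with zero initial data, then
\begin{equation}\label{free}
\|\partial_tw\|_{L^qL^r}\lesssim\|F\|_{L^1H^\beta}.
\end{equation}

\emph{Heat semigroups.} With Dirichlet conditions, $e^{-sP_\gamma}$ and $e^{-sP_*}$ are symmetric sub-Markovian semigroups. The quadratic form of $P_\gamma$ dominates $\gamma^{-1}\|\partial_xf\|_2^2+\|\nabla_yf\|_2^2$. Nash's inequality \cite[Section 2.4]{dav} therefore gives, for $1\leq r_0\leq r\leq\infty$,
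\begin{equation}\label{heat}
\|e^{-sP_\gamma}\|_{L^{r_0}\to L^r}\lesssim(\gamma^{1/2}s^{-d/2})^{\frac1{r_0}-\frac1r}.
\end{equation}
Since $P_*$ is injective, the Littlewood--Paley--Stein inequality \cite{stein,cow} gives, for $1<r<\infty$ and $f\in L^2\cap L^r$,
\begin{equation}\label{LP}
\|f\|_r\lesssim\Big\|\Big(\int_0^\infty|sP_*e^{-sP_*}f|^2\frac{ds}s\Big)^{1/2}\Big\|_r .
\end{equation}

\emph{Endpoint summation} \cite[Sections 5 and 6]{kt}. Let $d\geq4$, $r=\frac{2(d-1)}{d-3}$ and $\sigma_i=\frac12-\frac1{r_i}$. Suppose that, on some measure space, the bilinear forms $\mathcal B_j$ are bounded on $L^2L^{r_1'}\times L^2L^{r_2'}$ by $2^{j(1-\frac{d-1}2(\sigma_1+\sigma_2))}$, for all $(r_1,r_2)$ near $(r,r)$. Then
\begin{equation}\label{KT}
\sum_j|\mathcal B_j(F_1,F_2)|\lesssim\|F_1\|_{L^2L^{r'}}\|F_2\|_{L^2L^{r'}} .
\end{equation}

\end{document}
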